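\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\zz}{\mathbf{z}}

\title{Nonlinear rigidity of zeros of stationary Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

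\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be the common zero set of $d$ independent copies of a stationary Gaussian field on $\R^d$ with compact spectrum $\Sigma$, and let $\rho$ be the intensity of $Z$. We show that if $\rho>|\Sigma|$, then the zeros outside any bounded set determine the positions of all the zeros inside it. If $\rho<|\Sigma|$ and the field has a regular spectral density, then $Z$ is not even number rigid. Kolmogorov's criterion does not detect this transition: when the field has a spectral density, $Z$ is never linearly rigid. If the covariance is the tensor power of the sine kernel, the zeros are rigid exactly when $d\ge5$. We also prove maximal rigidity for the nodal and critical points of Berry's random waves and for the zeros of Gaussian entire maps of $\C^n$, $n\ge 2$.
\end{abstract}

\section{Introduction}

We ask when the zero set of a stationary Gaussian process is rigid.

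Ghosh \cite{Gh} and Ghosh and Peres \cite{GP} discovered that for the sine process, the Ginibre process and the zeros of the Gaussian entire function, the points outside a bounded window determine how many points lie inside. Their proofs approximate this number by linear statistics of the outside points. Bufetov, Dabrowski and Qiu \cite{BDQ} studied this mechanism under the name of linear rigidity, and decided it by Kolmogorov's criterion: the inverse of the spectral density of the point process must fail to be integrable. They also showed that the criterion is not met by the determinantal process on $\R^2$ whose kernel is the tensor square of the sine kernel. The linear theory was developed further by Ghosh and Lebowitz \cite{GL1,GL2} and by Lachi\`eze-Rey \cite{LR2}. It uses only second moments, and when its answer is negative, it leaves open whether the process is rigid.

Some stationary processes are known to be rigid for other reasons. Peres and Sly \cite{PS} found a transition, at a non-explicit noise level, for Gaussian perturbations of $\Z^d$, $d\ge3$. Klatt and Last \cite{KL} treated intersections of Poisson hyperplanes. Closest to our subject, Lachi\`eze-Rey \cite{LR1} gave an example of a Gaussian process on $\R$, whose spectral measure is a particular Bernoulli convolution, with maximally rigid zeros. Kiro and Nishry \cite{KN} constructed non-stationary Gaussian entire functions with completely rigid zeros, and Bj\"orklund \cite{Bj} showed that maximal rigidity is a generic property. We are not aware of any earlier criterion for the rigidity of real Gaussian zeros in terms of the covariance.

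We give such a criterion. Let $F:\R^d\to\R^d$ have independent stationary Gaussian components with common spectral measure $\mu$, and let $\Sigma$ be the support of $\mu$. The zero set $Z$ has intensity $\rho$ given by the Kac--Rice formula. For compact $\Sigma$ we prove that
\[
\rho>|\Sigma|\ \Longrightarrow\ Z\text{ is maximally rigid},\qquad
\rho<|\Sigma|\ \Longrightarrow\ Z\text{ is not number rigid}.
\]
The first implication is Theorem \ref{main}; it assumes that $\mu$ has no atoms and is not carried by a hyperplane. The second is Corollary \ref{dichotomy}; it assumes a regular spectral density. If $\mu$ has a density, then in both regimes the number variance is at least of the order of the volume and $Z$ is not linearly rigid (Proposition \ref{linear}). In particular, in every dimension there are isotropic fields with rapidly decreasing covariance whose zeros are maximally rigid and not hyperuniform. Section \ref{applications} contains the examples.

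The number $|\Sigma|$ is Landau's critical density \cite{La}, the number of degrees of freedom of $F_j$ per unit volume. That a signal may have more zeros than degrees of freedom is the idea behind Logan's theorem on band-pass signals \cite{Lo}. Counting alone is not enough, however: the function $\varphi(x)\sin\pi x$ vanishes on $\Z$, while its spectrum may have arbitrarily small measure. The main step is to show that Gaussian zeros admit no such coincidences. It is an analogue, with von Neumann dimension in place of ordinary dimension, of the general position theorem for hyperplane sections of a curve \cite[Ch.~III]{ACGH}.

We do not treat the critical case $\rho=|\Sigma|$. The determinantal process with kernel $\widehat{\chi_\Sigma}(x-y)$ has exactly the critical intensity, and our method does not decide whether the planar determinantal example of \cite{BDQ} is number rigid.

Here are the definitions. For a point process $X$ on $\R^d$ and a Borel set $B$, write $N_B=\#(X\cap B)$. We say that one random object \emph{determines} another if the second is almost surely equal to a measurable function of the first.

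\begin{defn}[\cite{BDQ}]
A stationary point process is \textbf{linearly rigid} if, for each $\lambda>0$, the number of points in the cube $[-\lambda/2,\lambda/2)^d$ belongs to the closed linear span in $L^2$ of the numbers of points in its translates by $\lambda n$, $n\in\Z^d\setminus\{0\}$.
\end{defn}

\begin{defn}[\cite{GP,GL2}]
A point process $X$ is \textbf{number rigid} if $X\setminus B$ determines $N_B$ for each bounded Borel set $B$ with negligible boundary. It is \textbf{maximally rigid} if $X\setminus B$ determines $X$ for each bounded Borel set $B$.
\end{defn}

\section{A dimension criterion for maximal rigidity}

We use the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. Write $B_r$ for the open ball of radius $r$ about the origin, $\langle x\rangle=1+|x|$, and $Q=[0,1)^d$. The integer translates of $Q$ are called cells. The letter $C$ denotes constants whose value may change.

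Let $\Sigma\subset\R^d$ be compact and symmetric, and set $\Sigma_\delta=\Sigma+\overline{B_\delta}$. Let $\PW_\Sigma$ be the real Hilbert space of real functions in $L^2(\R^d)$ whose Fourier transform vanishes off $\Sigma$. Let $\BB_\Sigma$ be the space of real continuous functions of at most polynomial growth whose distributional Fourier transform is supported in $\Sigma$. All these functions are real-analytic, and $\PW_\Sigma$ is closed under differentiation. Writing $f=f*\chi$, with $\chi$ a Schwartz function and $\widehat\chi=1$ on $\Sigma$, we get the Plancherel--P\'olya inequality
\begin{equation}\label{PP}
\sum_{n\in\Z^d}\ \sup_{|x-n|\le r}|\partial^\alpha f(x)|^2\le C_{\alpha,r,\Sigma}\|f\|^2,\qquad f\in\PW_\Sigma .
\end{equation}

We need the elementary properties of von Neumann dimension (see \cite[Ch.~1]{Lu}), which we recall in our setting. Let $\Z^d$ act on a probability space, preserving the measure. A random configuration, closed subspace or operator is \emph{equivariant} if it is measurable and the action translates it. The intensity of an equivariant configuration $X$ is $\rho(X)=\E\#(X\cap Q)$. Our subspaces lie in $L^2(\R^d)$ or in $\ell^2(X)$. Our operators have norms bounded by deterministic constants, and are extended by zero on the orthogonal complement of their domain. For an equivariant operator $A$, set
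\[
\|A\|_2^2=\E\|A\chi_Q\|_{\mathrm{HS}}^2 .
\]
Equivariance gives $\E\|\chi_{Q+n}A\chi_Q\|^2_{\mathrm{HS}}=\E\|\chi_QA\chi_{Q-n}\|^2_{\mathrm{HS}}$. Summing over $n$, we obtain $\|A\|_2=\|A^*\|_2$. Hence $\|AA'\|_2$ is bounded both by $\|A\|\,\|A'\|_2$ and by $\|A\|_2\|A'\|$, where $\|\cdot\|$ is the essential supremum of the operator norm.

For an equivariant subspace $\EE$ with orthogonal projection $P_\EE$, put $\dim\EE=\|P_\EE\|_2^2$. This quantity is additive on orthogonal sums and vanishes only if $\EE=0$ almost surely. We have
\[
\dim\PW_\Sigma=|\Sigma|,\qquad\dim\ell^2(X)=\rho(X).
\]

\begin{lem}\label{dim}
Let $\EE\subset\PW_\Sigma$ be an equivariant subspace and $X$ an equivariant configuration of finite intensity.
\begin{enumerate}
\item[(i)] For an equivariant operator $A$, we have $\dim\EE=\dim(\EE\cap\ker A)+\dim\overline{A\EE}$.
\item[(ii)] For each $\alpha$, we have $\dim\{f\in\EE:\partial^\alpha f|_X=0\}\ge\dim\EE-\rho(X)$.
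\item[(iii)] If for every $z\in X$ some $f\in\EE$ vanishes on $X\setminus\{z\}$ but not at $z$, then $\rho(X)\le\dim\EE$.
\end{enumerate}
\end{lem}

\begin{proof}
The polar decomposition of $AP_\EE$ gives an equivariant partial isometry $U$ from $\EE\ominus(\EE\cap\ker A)$ onto $\overline{A\EE}$. The identity $\|U\|_2=\|U^*\|_2$ is (i). Let $n(z)$ be the number of points of $X$ in the cell of $z$. By \eqref{PP}, the operator $f\mapsto(n(z)^{-1/2}\partial^\alpha f(z))_{z\in X}$ is bounded from $\PW_\Sigma$ to $\ell^2(X)$. Applying (i) to it gives (ii). Under the assumption of (iii), this operator with $\alpha=0$ maps $\EE$ onto a dense subspace, and (i) gives (iii).
\end{proof}

Given a point process $Z$, let $u=(u_{n,j})_{n\in\Z^d,\,j\ge1}$ be uniform variables in $[0,1]$, independent of each other and of everything else. Give the label $u_{n,j}$ to the $j$-th point of $Z\cap(Q+n)$ in lexicographic order, and let $Z_p$ be the set of points with label at most $p$. Thus $Z_p$ is the independent $p$-thinning of $Z$. Call $X$ a \emph{uniqueness set} for $\PW_\Sigma$ if no nonzero function of $\PW_\Sigma$ vanishes on $X$.

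\begin{prop}\label{criterion}
Let $F:\R^d\to\R^m$ be a stationary random map with components in $\BB_\Sigma$, whose zero set $Z$ is a point process of finite intensity. Assume that for some $q\in[0,1)$ the set $Z_q$ is almost surely a uniqueness set for $\PW_\Sigma$. Then $Z_p$ determines $Z$ for every $p>q$, and $Z$ is maximally rigid.
\end{prop}

\begin{cor}\label{null}
If $|\Sigma|=0$, then the zero set of every such map $F$ is maximally rigid and is determined by $Z_p$ for every $p>0$.
\end{cor}

The corollary is the case $q=0$, $\PW_\Sigma=0$. Neither statement requires $F$ to be Gaussian.

\begin{proof}[Proof of Proposition \ref{criterion}]
Fix $p\in(q,1]$. For $\delta>0$, set $V_\delta=\{f\in\PW_{\Sigma_\delta}:f|_{Z_q}=0\}$. By assumption, the orthogonal projection onto $\PW_{\Sigma_\delta}\ominus\PW_\Sigma$ is injective on $V_\delta$. Lemma \ref{dim}(i) gives
\[
\dim V_\delta\le|\Sigma_\delta|-|\Sigma|.
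\]
Let $Y_\delta$ be the set of $z\in Z$ for which some $f\in\PW_{\Sigma_\delta}$ vanishes on $Z_p\setminus\{z\}$ but not at $z$. This is a measurable condition, since it says that the reproducing kernel at $z$ is not in the closed span of those at the points of $Z_p\setminus\{z\}$. It does not involve the label of $z$. Therefore $Y_\delta\cap(Z_p\setminus Z_q)$ has intensity $(p-q)\rho(Y_\delta)$. For a point of this set, the corresponding function $f$ lies in $V_\delta$ and vanishes at all other points of the set. By Lemma \ref{dim}(iii),
\[
(p-q)\rho(Y_\delta)\le|\Sigma_\delta|-|\Sigma|.
\]
The right side tends to zero with $\delta$, because $\Sigma$ is compact. Thus $\bigcap_{k}Y_{1/k}$ is almost surely empty.

Suppose that $G\in\BB_\Sigma$ vanishes on $Z_p$ and that $G(z)\neq0$ for some $z\in Z$. Take a real Schwartz function $\varphi$ with spectrum in $B_\delta$ and $\varphi(z)\ne0$. Then $\varphi G\in\PW_{\Sigma_\delta}$, so $z\in Y_\delta$, and this holds for every $\delta$. Consequently, almost surely, the set $X=Z_p$ has the following property:
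\begin{equation}\label{closure}
\text{every $G\in\BB_\Sigma$ that vanishes on $X$ vanishes on $Z$.}
\end{equation}
Now let $B$ be bounded and take $p<1$. Given $F$, the event $Z_p\cap B=\emptyset$ has positive probability. Hence \eqref{closure} also holds almost surely for $X=Z\setminus B$.

In either case, let $F$ and $F'$ be two conditionally independent samples given $X$, with zero sets $Z$ and $Z'$. The components of $F'$ vanish on $X$, so \eqref{closure} gives $Z\subset Z'$. By symmetry $Z=Z'$. The conditional law of $Z$ given $X$ is therefore a Dirac mass.
\end{proof}

\section{A sufficient condition for maximal rigidity}

From now on, $\mu$ is a symmetric probability measure on $\R^d$ with support $\Sigma$. We assume that $\mu$ has no atoms, that all its moments are finite, and that the matrix
\[
M=\int\xi\xi^T d\mu(\xi)
\]
is invertible. Let $F=(F_1,\dots,F_d)$, where the $F_j$ are independent centred Gaussian fields with $\E F_j(x)F_j(y)=\int e^{2\pi i\xi\cdot(x-y)}d\mu(\xi)$.

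We use the following standard facts. The field $F$ is smooth, and if $\Sigma$ is compact then $F_j\in\BB_\Sigma$ almost surely. The vector $F(x)$ is independent of the Jacobian matrix $DF(x)$, whose rows have covariance $4\pi^2M$. Almost surely $DF$ is invertible at every zero, and by the Kac--Rice formula \cite[Ch.~6]{AW} the zero set $Z=Z(F)$ has intensity
\begin{equation}\label{rho}
\rho=d!\,\kappa_d\sqrt{\det M},
\end{equation}
where $\kappa_d$ is the volume of the unit ball. Since $\mu$ has no atoms, $F$ is weakly mixing under $\Z^d$ by the Fomin--Grenander--Maruyama theorem, and so the pair $(F,u)$ is ergodic.

\begin{thm}\label{main}
Assume that $\Sigma$ is compact and that $\rho>|\Sigma|$. Then $Z$ is maximally rigid. Moreover, $Z_p$ determines $Z$ for every $p>|\Sigma|/\rho$.
\end{thm}

By Proposition \ref{criterion}, it suffices to apply the next statement to $X=Z_q$ with $|\Sigma|/\rho<q<p$.

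\begin{prop}[General position]\label{general}
Let $\Sigma$ be compact, and let $X\subset Z$ be an equivariant function of $(F,u)$ with $\rho(X)>|\Sigma|$. Then $X$ is almost surely a uniqueness set for $\PW_\Sigma$.
\end{prop}

Call such a set $X$ \emph{tame} if, for some constant $L$, each cell contains at most $L$ points of $X$ and $\|DF(z)^{-1}\|\le L$ for all $z\in X$. For tame $X$, the restriction operator $T:\PW_\Sigma\to\ell^2(X)$ is bounded by \eqref{PP}. Put
\[
V(X)=\ker T,\qquad \RR(X)=\ker T^*.
\]
The elements of $\RR(X)$ are the linear relations between the values of functions of $\PW_\Sigma$ on $X$. For $g\in V(X)$ and $z\in X$, define
\[
m_g(z)=(DF(z)^{-1})^T\nabla g(z)\in\R^d .
\]
By \eqref{PP}, each coordinate $m_{g,j}$ belongs to $\ell^2(X)$.

\begin{lem}\label{multiplier}
Let $X$ be tame. Almost surely, for all $g\in V(X)$, $c\in\RR(X)$ and $j\le d$, the pointwise product $m_{g,j}c$ belongs to $\RR(X)$.
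\end{lem}

We first show how the lemma implies the proposition.

\begin{proof}[Proof of Proposition \ref{general}]
We may assume that $|\Sigma|>0$. Remove from $X$ the points with $\|DF(z)^{-1}\|>L$ and the points in cells containing more than $L$ zeros. For large $L$ the intensity still exceeds $|\Sigma|$, so we may assume that $X$ is tame. By Lemma \ref{dim}(i), $\dim\RR(X)\ge\rho(X)-|\Sigma|>0$. By ergodicity, $\RR(X)\ne0$ almost surely.

Let $X'\subset X$ be the union of the supports of the elements of $\RR(X)$. It is a nonempty tame equivariant set, and $\RR(X')=\RR(X)$. Take $g\in V(X')$ and $j\le d$. Multiplication by $m_{g,j}$ is a compact self-adjoint operator on $\ell^2(X')$, and by Lemma \ref{multiplier} it preserves $\RR(X')$. So do its spectral projections. Thus, for $c\in\RR(X')$ and $t\neq0$, the restriction of $c$ to the finite set $\{m_{g,j}=t\}$ is again a relation.

A finitely supported relation $c'$ is zero, because the exponential sum $\sum_z c'(z)e^{2\pi i\xi\cdot z}$ vanishes almost everywhere on $\Sigma$, a set of positive measure. It follows that $m_{g,j}c=0$ for all $c\in\RR(X')$. By the definition of $X'$, we get $m_g=0$, that is, $\nabla g=0$ on $X'$.

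We have shown that $V(X')$ is closed under differentiation. Hence every $g\in V(X')$ vanishes to infinite order at the points of $X'$, and $g=0$ by analyticity. Finally, $V(X)\subset V(X')=0$.
\end{proof}

It remains to prove the lemma. We move the zeros by a perturbation that preserves the law of $F$. The dimension of $V(X)$ cannot change, and this forces a first-order compatibility condition.

\begin{proof}[Proof of Lemma \ref{multiplier}]
Let $\widetilde F$ be a copy of $F$, independent of $(F,u)$. For $0<\theta<1$, put
\[
F_\theta=F\cos\theta+\widetilde F\sin\theta,\qquad X_\theta=X(F_\theta,u).
\]
The pair $(F_\theta,u)$ has the law of $(F,u)$, so $\dim V(X_\theta)=\dim V(X)$. For $z\in X$, set
\[
v(z)=-DF(z)^{-1}\widetilde F(z),\qquad a(z)=(1+|\widetilde F(z)|)^{-1}.
\]
Define bounded equivariant operators $S,S':\PW_\Sigma\to\ell^2(X)$ by
\[
Sf(z)=a(z)f(z),\qquad S'f(z)=a(z)\,v(z)\cdot\nabla f(z).
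\]
Note that $\ker S=V(X)$. Let $P$ and $\Pi$ be the orthogonal projections onto $\ker S$ and $\ker S^*$.

\medskip
{\bf Step 1: following the zeros.} The pairs $(F_\theta,u)$ have a fixed law and converge to $(F,u)$ as $\theta\to0$, the fields converging locally in $C^2$. By Lusin's theorem, the measurable map $X$ is continuous on a compact set of probability arbitrarily close to one. Hence $X_\theta\to X$ vaguely, in probability. We let $\theta\to0$ along a sequence for which this convergence is almost sure.

Call $z\in X$ \emph{good} if $|v(z)|\le\theta^{-1/4}$ and $X_\theta$ contains a point $z_\theta$ with
\[
|z_\theta-z-\theta v(z)|\le\theta^{3/2}.
\]
By the implicit function theorem, for small $\theta$ the map $F_\theta$ has exactly one zero in a fixed small neighbourhood of $z$, and this zero is $z+\theta v(z)+O(\theta^2)$. Since $X_\theta\to X$, it eventually belongs to $X_\theta$. Thus every point of $X$ is eventually good. By dominated convergence, the intensity of the bad points tends to zero.

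Let $W_\theta$ consist of those $f\in V(X_\theta)$ for which $f$ and $\nabla f$ vanish at all bad points, and let $P_\theta$ be the projection onto $W_\theta$. By Lemma \ref{dim}(ii),
\begin{equation}\label{dimW}
\dim W_\theta\ge\dim V(X)-o(1).
\end{equation}
If $f\in W_\theta$ and $z$ is good, then $f(z_\theta)=0$ and $|z_\theta-z|\le2\theta^{3/4}$. Taylor's formula gives
\[
|f(z)+\theta v(z)\cdot\nabla f(z)|\le C\theta^{3/2}\sup_{|x-z|\le2}\big(|\nabla f(x)|+\|D^2f(x)\|\big).
\]
At bad points the left side is zero. Summing squares and using \eqref{PP}, we obtain
\begin{equation}\label{approx}
\|(S+\theta S')P_\theta\|\le C\theta^{3/2}.
\end{equation}

\medskip
{\bf Step 2: $\Pi S'P=0$.} By \eqref{approx}, $\|SP_\theta\|\le C\theta$. For $\eta>0$, let $E_\eta$ be the spectral projection of $S^*S$ for the interval $(0,\eta^2]$. Then $\|(1-P-E_\eta)P_\theta\|\le C\theta/\eta$, so that
\[
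\|(1-P)P_\theta\|_2\le\|E_\eta\|_2+C\theta\eta^{-1}|\Sigma|^{1/2}.
\]
Since $\|E_\eta\|_2\to0$ as $\eta\to0$ by dominated convergence, we get $\|(1-P)P_\theta\|_2\to0$. Together with \eqref{dimW}, this gives
\[
\|P_\theta P\|_2^2=\|PP_\theta\|_2^2=\dim W_\theta-\|(1-P)P_\theta\|_2^2\ge\dim V(X)-o(1).
\]
Therefore $\|(1-P_\theta)P\|_2^2=\dim V(X)-\|P_\theta P\|_2^2\to0$. On the other hand, $\Pi S=0$, so \eqref{approx} yields $\|\Pi S'P_\theta\|\le C\theta^{1/2}$. Consequently
\[
\|\Pi S'P\|_2\le\|\Pi S'P_\theta\|\,\|P\|_2+\|S'\|\,\|(1-P_\theta)P\|_2\longrightarrow0 .
\]

\medskip
{\bf Step 3: averaging over $\widetilde F$.} Fix $(F,u)$ such that $\Pi S'P=0$ for almost every $\widetilde F$. Take $g\in V(X)$ and $c\in\RR(X)$. The sequence $c/a$ is almost surely in $\ell^2(X)$, since its squared norm has finite expectation with respect to $\widetilde F$. Also $S^*(c/a)=T^*c=0$. Hence, almost surely,
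\[
0=\langle c/a,S'g\rangle=-\sum_{z\in X}c(z)\,m_g(z)\cdot\widetilde F(z).
\]
The coefficients $c\,m_{g,j}$ are in $\ell^1(X)$. Computing the variance, we find
\[
\sum_{j=1}^d\int\Big|\sum_{z\in X}c(z)m_{g,j}(z)e^{2\pi i\xi\cdot z}\Big|^2d\mu(\xi)=0 .
\]
Each of these exponential sums is continuous, so it vanishes on all of $\Sigma$. Integrating it against $\widehat f$ gives $\sum_zc(z)m_{g,j}(z)f(z)=0$ for every $f\in\PW_\Sigma$. This means that $m_{g,j}c\in\RR(X)$.
\end{proof}

\section{A sufficient condition for the absence of rigidity}

In this section $\Sigma$ need not be compact.

\begin{thm}\label{converse}
Assume that there are a compact symmetric set $K$ with $|K|>\rho$ and numbers $c,\delta>0$ such that $\mu\ge c\,\chi_{K_\delta}(\xi)d\xi$. Then $Z$ is not number rigid.
\end{thm}

Call $\mu$ \emph{regular} if $\Sigma$ is compact and $\mu$ has a density that is continuous and positive on an open subset of $\Sigma$ of full measure. If $\mu$ is regular and $\rho<|\Sigma|$, then a suitable $K$ exists by inner regularity of Lebesgue measure and the symmetry of $\mu$. Theorems \ref{main} and \ref{converse} thus give the following dichotomy.

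\begin{cor}\label{dichotomy}
Let $\mu$ be regular. If $d!\,\kappa_d\sqrt{\det M}>|\Sigma|$, then $Z$ is maximally rigid. If $d!\,\kappa_d\sqrt{\det M}<|\Sigma|$, then $Z$ is not number rigid.
\end{cor}

\begin{rem}
Theorem \ref{converse} also applies whenever $\mu$ has a density that is continuous and positive on all of $\R^d$, for instance to the covariance $e^{-|x|^2}$.
\end{rem}

To prove the theorem, we perturb $F$ so as to create a zero while leaving the distant zeros in place. Consider triples $(f,\varphi,v)$, where $f\in\PW_K$, $v\in\R^d$, and $\varphi$ is a real Schwartz function with spectrum in $\overline{B_\delta}$. They form a separable metrizable space. For a finite set $\zz\subset\R^d$, let $P_\zz$ be the orthogonal projection onto the functions of $\PW_K$ that vanish on $\zz$, and put
\[
h_\zz=\varphi\cdot(P_\zz f)\,v,\qquad J_\zz(F)=\prod_{z\in\zz}|\det DF(z)| .
\]
The map $h_\zz:\R^d\to\R^d$ vanishes on $\zz$ and has spectrum in $K_\delta$. By \eqref{PP},
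\begin{equation}\label{decay}
|h_\zz(x)|+\|Dh_\zz(x)\|\le\Lambda\langle x\rangle^{-3d-3},
\end{equation}
where $\Lambda$ does not depend on $\zz$ and is a locally bounded function of the triple.

\begin{lem}\label{create}
There are a deterministic triple $(f,\varphi,v)$, an integer $r\ge1$ and an event $A$ of positive probability with the following property. Write $N(F)$ for the number of zeros of $F$ in $B_r$, and $D_R=\{r<|x|<R\}$. On $A$, for every integer $R>r$, the set $\zz=Z(F)\cap D_R$ satisfies
\[
\text{\rm(a)}\ \ Z(F+h_\zz)\cap D_R=\zz,\qquad
\text{\rm(b)}\ \ J_\zz(F+h_\zz)\ge\tfrac12J_\zz(F),\qquad
\text{\rm(c)}\ \ N(F+h_\zz)>N(F).
\]
\end{lem}

The proof of this lemma is given after that of the theorem.

\begin{proof}[Proof of Theorem \ref{converse}]
Write $F=F^{(1)}+F^{(2)}$, with independent summands whose components have spectral measures $c\chi_{K_\delta}d\xi$ and $\mu-c\chi_{K_\delta}d\xi$. Set $\Phi=(F^{(1)},F^{(2)})$. For distinct points $\zz=(z_1,\dots,z_k)$, the Gaussian vector $F(\zz)=(F(z_1),\dots,F(z_k))$ is nondegenerate, because $|K|>0$. Let $p_\zz$ be its density at the origin, and let $\gamma_\zz$ be the Gaussian law of $\Phi$ conditioned on $F(\zz)=0$. The weighted Kac--Rice formula states that
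\[
\E\sum_{\substack{\zz\in(Z\cap D_R)^k\\ \text{distinct}}}\Psi(\zz,\Phi)=\int_{D_R^k}p_\zz\int\Psi(\zz,\Phi)J_\zz(F)\,d\gamma_\zz(\Phi)\,d\zz .
\]
See \cite[Thm.~6.4]{AW} for continuous weights. Both sides are measures, so the formula holds for all Borel $\Psi\ge0$. It follows that the conditional law of $\Phi$ given $Z\cap D_R=\zz$ is
\begin{equation}\label{conditional}
d\nu_\zz=\mathrm{const}_\zz\cdot J_\zz(F)\,\mathbf 1\{Z(F)\cap D_R=\zz\}\,d\gamma_\zz .
\end{equation}

Take the triple, $r$ and $A$ from Lemma \ref{create}. For fixed $\zz$, consider the linear functional $\ell_\zz(\Phi)=c^{-1}\int h_\zz\cdot F^{(1)}dx$. Its covariance with $F^{(1)}(x)$ is $h_\zz(x)$, its covariance with $F^{(2)}(x)$ is zero, and its variance is $\|h_\zz\|^2/c$. Since $h_\zz$ vanishes on $\zz$, this functional is independent of $F(\zz)$, so the same covariances hold under $\gamma_\zz$. The Cameron--Martin formula gives
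\begin{equation}\label{CM}
\int\Psi(\Phi)\,d\gamma_\zz=\int\Psi\big(\Phi+(h_\zz,0)\big)\,e^{-\ell_\zz(\Phi)-\|h_\zz\|^2/2c}\,d\gamma_\zz .
\end{equation}
By \eqref{decay}, $\sup_\zz|\ell_\zz(\Phi)|$ is almost surely finite and $\sup_\zz\|h_\zz\|<\infty$. After shrinking $A$, we may therefore assume that on $A$ the exponential factor in \eqref{CM} is at least $2\beta$ for all $\zz$, where $\beta>0$ is a constant.

Suppose that $Z$ is number rigid. Almost surely there are no zeros on $\partial B_r$. By martingale convergence, there are measurable functions $n_R$ such that
\[
\varepsilon_R:=\PP\big(N(F)\ne n_R(Z\cap D_R)\big)\longrightarrow0\qquad(R\to\infty).
\]
Let $A_\zz$ be the set of $\Phi\in A$ with $Z(F)\cap D_R=\zz$ and $N(F)=n_R(\zz)$. By \eqref{conditional}, \eqref{CM} and properties (a) and (b),
\[
\nu_\zz\big(A_\zz+(h_\zz,0)\big)\ge\beta\,\nu_\zz(A_\zz).
\]
By (c), we have $N>n_R(\zz)$ on the translated set. Averaging over $\zz$, we obtain $\varepsilon_R\ge\beta(\PP(A)-\varepsilon_R)$. This is impossible for large $R$.
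\end{proof}

For Lemma \ref{create} we need a quantitative form of Bulinskaya's lemma; estimates of this kind are used in \cite{NS}. Let $\sigma(x)$ be the smallest singular value of $DF(x)$.

\begin{lem}\label{transversal}
Almost surely there is $\gamma>0$ such that $|F(x)|+\sigma(x)\ge\gamma\langle x\rangle^{-2d-2}$ for all $x$, and $|F(x)|\ge\gamma\langle x\rangle^{-2d-2}$ whenever $|x|$ is a positive integer.
\end{lem}

\begin{proof}
The $C^2$ norm of $F$ on a ball of fixed radius has Gaussian tails. Hence, almost surely, for all but finitely many $n$ this norm is at most $t=\langle n\rangle$ on the $1$-neighbourhood of $Q+n$. Suppose that this bound holds, and that $|F|+\sigma\le\eta\le1$ at some point of $Q+n$. Then $|F|+\sigma\le Ct\eta$ on a ball of radius $\eta$.

We have $\PP(|F(0)|\le s)\le Cs^d$. We also have $\PP(\sigma(0)\le s)\le Cs$, because $\sigma\le s$ forces some row of $DF$ to lie within $\sqrt d\,s$ of the span of the others. By independence of $F(x)$ and $DF(x)$, and Markov's inequality for the volume of the set $\{|F|+\sigma\le Ct\eta\}$, our event has probability at most $C\eta^{-d}(t\eta)^{d+1}=Ct^{d+1}\eta$. For $\eta=t^{-2d-2}$ this is summable over $n\in\Z^d$. The Borel--Cantelli lemma gives the first bound outside a compact set. On a compact set, $|F|+\sigma$ is continuous and almost surely positive.

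For the sphere of integer radius $t$, the same argument applied to its $\eta$-neighbourhood gives the bound $C\eta^{-d}\cdot t^{d-1}\eta\cdot(t\eta)^d=Ct^{2d-1}\eta$. This is summable over $t$ for $\eta=t^{-2d-2}$. Since almost surely none of these spheres contains a zero, the second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{create}]
By Lemma \ref{dim}(ii), the functions of $\PW_K$ vanishing on $Z$ form a space of dimension at least $|K|-\rho>0$. So with positive probability there is such a function $g\neq0$. Fix a realization for which $g$ exists, Lemma \ref{transversal} holds, $\det DF(0)\neq0$, and $\sum_{z\in Z}\langle z\rangle^{-d-1}<\infty$. The last two conditions hold almost surely.

As $g$ is analytic, there is $x_0$ with $g(x_0)\ne0$ and $\det DF(x_0)\neq0$. In particular $x_0\notin Z$. Multiplying a suitable Schwartz function by an affine function, we find an admissible $\varphi$ with $(\varphi g)(x_0)=1$ and $\nabla(\varphi g)(x_0)=0$. For $v=-F(x_0)$, the map $F+\varphi g\,v$ has a nondegenerate zero at $x_0$. Every $z\in Z$ is also a zero of this map, with Jacobian
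\[
\det DF(z)\,\big(1+\nabla(\varphi g)(z)\cdot DF(z)^{-1}v\big).
\]
Change $v$ slightly so as to avoid countably many hyperplanes. Then all points of $Z$ are nondegenerate zeros of $F+\varphi g\,v$, and there is still a nondegenerate zero $x_1\notin Z$.

Fix a neighbourhood of the triple $(g,\varphi,v)$ on which \eqref{decay} holds with one constant $\Lambda$. Choose an integer $r>|x_1|$ so large that
\[
\Lambda\langle r\rangle^{-d-1}<\gamma,\qquad\frac\Lambda\gamma\sum_{z\in Z,\ |z|>r}\langle z\rangle^{-d-1}<\frac1{2d}.
\]
Take any triple in this neighbourhood and any integer $R>r$. Let $\zz=Z\cap D_R$ and $h=h_\zz$. Then $|h(x)|+\|Dh(x)\|<\gamma\langle x\rangle^{-2d-2}$ for $|x|\ge r$.

By Lemma \ref{transversal}, for $s\in[0,1]$ the map $F+sh$ has no zero on $\partial D_R$. At each of its zeros in $D_R$ we have $|F|\le|h|$, hence $\sigma>\|Dh\|$, so that zero is nondegenerate. The number of zeros in $D_R$ is therefore independent of $s$. Since the points of $\zz$ remain zeros, (a) follows. Next,
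\[
\frac{J_\zz(F+h)}{J_\zz(F)}\ge\prod_{z\in\zz}\Big(1-\frac{\|Dh(z)\|}{\sigma(z)}\Big)^d\ge1-\frac{d\Lambda}{\gamma}\sum_{z\in\zz}\langle z\rangle^{-d-1}\ge\frac12,
\]
which is (b).

Finally, $P_\zz g=g$ for every finite $\zz\subset Z$, so $\|P_\zz f-g\|\le\|f-g\|$. If the triple is close enough to $(g,\varphi,v)$, then $h_\zz$ is close to $\varphi g\,v$ in $C^1(\overline{B_r})$, uniformly in $\zz\subset Z$. The map $F+\varphi g\,v$ has at least $N(F)+1$ nondegenerate zeros in $B_r$, and these persist under small perturbations. This gives (c).

Thus, with positive probability, there is an $r$ for which (a)--(c) hold for all $R$ and all triples in a nonempty open set. This open set meets a fixed countable dense set of triples. Hence one of countably many choices of a triple and of $r$ works with positive probability.
\end{proof}

\section{Failure of linear rigidity}

\begin{prop}\label{linear}
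Assume that $\mu$ is not singular. There are $c,\varepsilon>0$ such that, for every bounded compactly supported Borel function $f$,
\begin{equation}\label{variance}
\Var\sum_{z\in Z}f(z)\ge c\int_{|\xi|\le\varepsilon}|\widehat f(\xi)|^2d\xi .
\end{equation}
In particular, $\liminf_{R\to\infty}R^{-d}\,\Var N_{B_R}>0$, and $Z$ is not linearly rigid.
\end{prop}

\begin{rem}
For $d=1$, a linear lower bound on the number variance is proved in \cite{LR1}. The proof below is a form of the usual projection onto the second Wiener chaos, and is included for completeness.
\end{rem}

\begin{proof}
Choose a bounded symmetric set of positive Lebesgue measure on which $\mu$ has a positive bounded density and $\xi^TM^{-1}\xi-d$ is nonzero and of constant sign. Let $w$ be this density, extended by zero. Write $F=G+G'$ with independent summands, where the components of $G$ have spectral density $w$ and covariance $\phi=\widehat w$. The field $Y=|G|^2$ has the integrable covariance $2d\,\phi^2$, so
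\[
\Var\int f_1Y\le C\|f_1\|^2 .
\]

Under the Palm measure $\E^0$ of $Z$, we condition on $F(0)=0$ and weight by $|\det DF(0)|$. This weight is homogeneous of degree $d$ in $d^2$ Gaussian variables. After normalizing their covariance, rotation invariance gives
\[
\E^0\sum_j\nabla F_j(0)\nabla F_j(0)^T=(d+1)\,4\pi^2M,
\]
whereas the factor is $d$ under the original measure. Regressing $G_j(x)$ on $F_j(0)$ and $\nabla F_j(0)$, we get
\[
k(x):=\rho\,\big(\E^0Y(x)-\E Y(x)\big)=\rho\Big(\frac{\nabla\phi(x)^TM^{-1}\nabla\phi(x)}{4\pi^2}-d\,\phi(x)^2\Big).
\]
The function $k$ is even and integrable, and
\[
\widehat k(0)=\rho\int(\xi^TM^{-1}\xi-d)\,w(\xi)^2d\xi\neq0.
\]
By the Kac--Rice formula, for bounded compactly supported $f_1$,
\[
\Cov\Big(\sum_{z\in Z}f(z),\int f_1Y\Big)=\int(f*k)f_1 .
\]
The Cauchy--Schwarz inequality and duality give $\|f*k\|^2\le C\,\Var\sum_zf(z)$. Since $\widehat k$ is continuous, \eqref{variance} follows. Taking $f=\chi_{B_R}$ gives the bound on the number variance.

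Now take $\lambda$ so large that $[-\frac1{2\lambda},\frac1{2\lambda}]^d\subset B_\varepsilon$. Let $f$ be a finite linear combination of the indicators of the cubes $\lambda n+[-\lambda/2,\lambda/2)^d$, with coefficients $c_n$ and $c_0=1$. By Parseval's identity, the integral in \eqref{variance} is at least $(2/\pi)^{2d}\lambda^d\sum_nc_n^2\ge(2/\pi)^{2d}\lambda^d$. Thus the count in the central cube is at a positive distance from the span of the other counts.
\end{proof}

\section{Applications to stationary zero sets}\label{applications}

\subsection{Band-pass processes}

Let $d=1$, and let $\mu$ be uniform on $[-b,-a]\cup[a,b]$ with $0<a<b$. Then $|\Sigma|=2(b-a)$ and $\rho=2\sqrt{(a^2+ab+b^2)/3}$. The inequality $\rho>|\Sigma|$ is equivalent to $2b^2-7ab+2a^2<0$. Corollary \ref{dichotomy} gives the following.

\begin{cor}
The zeros of this process are maximally rigid if $b/a<(7+\sqrt{33})/4=3.186\ldots$, and are not number rigid if $b/a>(7+\sqrt{33})/4$.
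\end{cor}

For comparison, Logan's deterministic theorem \cite{Lo}, which recovers a band-pass signal from its zero crossings under an additional condition on the signal, requires $b/a<2$.

In any dimension, we may take for $\mu$ a smooth radial density that is positive exactly in the open shell $1<|\xi|<1+\eta$. As $\eta\to0$, the measure $|\Sigma|$ tends to zero while $\rho$ tends to a positive limit. Theorem \ref{main} and Proposition \ref{linear} then give the next statement.

\begin{cor}
For every $d\ge1$ there is an isotropic Gaussian field $F:\R^d\to\R^d$ with covariance in the Schwartz class whose zero set is maximally rigid, is not linearly rigid, and has number variance at least of the order of the volume.
\end{cor}

\subsection{Tensor powers of the sine kernel}

We now use the kernels $\widehat{\chi_\Sigma}(x-y)$ of \cite{BDQ} as covariances.

\begin{cor}
If the $F_j$ have covariance $\prod_{i=1}^d\frac{\sin\pi x_i}{\pi x_i}$, then $Z$ is maximally rigid for $d\ge5$ and is not number rigid for $d\le4$. If $\mu$ is uniform on a ball, then $Z$ is maximally rigid for $d\ge6$ and is not number rigid for $d\le5$.
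\end{cor}

\begin{proof}
For the cube $\Sigma=[-1/2,1/2]^d$ we have $M=I/12$, and \eqref{rho} gives $\rho/|\Sigma|=d!\,\kappa_d\,12^{-d/2}$. For $d=1,\dots,6$ this is approximately $0.58$, $0.52$, $0.60$, $0.82$, $1.27$, $2.15$. Passing from $d$ to $d+2$ multiplies it by $(d+1)\pi/6>1$.

For the unit ball we have $M=I/(d+2)$ and $\rho/|\Sigma|=d!\,(d+2)^{-d/2}$. For $d=1,\dots,6$ this is approximately $0.58$, $0.50$, $0.54$, $0.67$, $0.93$, $1.41$. Passing from $d$ to $d+1$ multiplies it by at least $(d+1)/\sqrt{e(d+3)}$, which exceeds $1$ for $d\ge4$. Corollary \ref{dichotomy} applies in both cases.
\end{proof}

\subsection{Random waves}

For $d\ge2$, Berry's random wave is the field $F_1$ whose spectral measure is uniform on a sphere. When $d=2$, the set $Z$ consists of the phase singularities of the complex wave $F_1+iF_2$ \cite{BD}. The critical points of $F_1$ also form a point process of finite intensity, by the Kac--Rice formula. A sphere has measure zero, so Corollary \ref{null} applies both to $F$ and to $\nabla F_1$.

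\begin{cor}
For $d\ge2$, the common zeros of $d$ independent random waves and the critical points of one random wave are maximally rigid. Each of these processes is determined by its independent $p$-thinning, for every $p>0$.
\end{cor}

\subsection{Gaussian entire maps}

Let $F:\C^n\to\C^n$ have components $F_j(z)=\sum_\alpha\zeta_{j,\alpha}z^\alpha/\sqrt{\alpha!}$, with independent standard complex Gaussian coefficients. Its zeros are almost surely simple and form a stationary process $Z$ of intensity $n!/\pi^n$; see \cite{BSZ}. The Bargmann--Fock space has $\pi^{-n}$ degrees of freedom per unit volume, so the case $n=1$ is critical. In that case, Ghosh and Peres \cite{GP} showed that the outside zeros determine the number and the sum of the inside zeros, and nothing more. For $n\ge2$ the intensity is supercritical, and the residue argument behind the Cayley--Bacharach theorem gives a direct proof of rigidity.

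\begin{thm}
For $n\ge2$, the zero set of the Gaussian entire map of $\C^n$ is maximally rigid.
\end{thm}

\begin{proof}
Almost surely $F$ has no zeros on the spheres of integer radius $R$. For an entire function $G$, the residue theorem \cite[Ch.~5, \S1]{GH} states that
\[
\sum_{z\in Z,\ |z|<R}\frac{G(z)}{\det DF(z)}=c_n\int_{|z|=R}\frac{G}{|F|^{2n}}\sum_{j=1}^n(-1)^{j-1}\overline{F_j}\,\Big(\bigwedge_{i\ne j}d\overline{F_i}\Big)\wedge dz_1\wedge\dots\wedge dz_n ,
\]
where $c_n$ is a constant. The right side is bounded in modulus by $C\,I_R\max_{|z|=R}|G|$, where
\[
I_R=\int_{|z|=R}|F|^{1-2n}\|DF\|^{n-1}
\]
is an integral with respect to surface measure. For fixed $z$ we have $F(z)=e^{|z|^2/2}\zeta$ and $DF(z)=e^{|z|^2/2}(\zeta\bar z^T+\Xi)$, where the vector $\zeta$ and the matrix $\Xi$ are independent and standard complex Gaussian. Since $\E|\zeta|^{1-2n}<\infty$, we get $\E I_R\le CR^{3n-2}e^{-nR^2/2}$. For $n\ge2$, it follows that $e^{3R^2/4}I_R\to0$ almost surely along the integers.

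On this event, let $G$ be entire with $G(z)=O(e^{2|z|^2/3})$, and suppose that $G$ vanishes on $Z$ outside a finite set $Y\subset Z$. Given $y\in Y$, multiply $G$ by a polynomial that equals $1$ at $y$ and vanishes on $Y\setminus\{y\}$. Applying the residue formula to the product and letting $R\to\infty$, we obtain $G(y)=0$. Thus $G$ vanishes on all of $Z$.

Finally, $\E\int|F(z)|^2e^{-4|z|^2/3}dz<\infty$, so the components of $F$ are almost surely $O(e^{2|z|^2/3})$. Hence two conditionally independent samples given $Z\setminus B$ have the same zeros, as at the end of the proof of Proposition \ref{criterion}.
\end{proof}

\end{document}
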